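\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{dummy}{Dummy}[section]
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{definition}[dummy]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[dummy]{Remark}

\newcommand\bC{\mathbb C}
\newcommand\bS{\mathbb S}
\newcommand\bZ{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cI{\mathcal I}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cS{\mathcal S}
\newcommand\sF{\mathsf F}
\newcommand\sK{\mathsf K}
\newcommand\sS{\mathsf S}
\newcommand\sT{\mathsf T}
\newcommand\sU{\mathsf U}
\newcommand\rB{\mathrm B}
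\newcommand\mono\hookrightarrow
\newcommand\epi\twoheadrightarrow
\newcommand\rev{\mathrm{rev}}
\newcommand\triv{\mathrm{triv}}
\newcommand\Spin{\mathrm{Spin}}
\newcommand\SO{\mathrm{SO}}
\newcommand\MSpin{\mathrm{MSpin}}
\newcommand\define[1]{\emph{#1}}
\newcommand\cat[1]{\mathbf{#1}}
\renewcommand\Vec{\cat{Vec}}
\newcommand\sVec{\cat{sVec}}
\DeclareMathOperator\Mod{\cat{Mod}}
\DeclareMathOperator\Rep{\cat{Rep}}
\DeclareMathOperator\homology{H}
\renewcommand\H{\homology}
\DeclareMathOperator\SH{SH}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Tors{Tors}
\DeclareMathOperator\sign{sign}
\DeclareMathOperator\coker{coker}
\DeclareMathOperator\Cliff{Cliff}
\DeclareMathOperator\FPdim{FPdim}
\DeclareMathOperator\NBFC{NBFC}
\DeclareMathOperator\Witt{Witt}
\DeclareMathOperator\MNE{MNE}

\title{Minimal nondegenerate extensions and spin bordism}
\author{Claude}
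\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
M\"uger asked whether a braided fusion category always embeds in a nondegenerate one of the smallest conceivable dimension. The group of obstructions is known when the M\"uger centre is Tannakian or is $\sVec$. We determine it for every centre. If the centre is $\Rep(G,z)$, the complete obstruction is a character of the torsion in the four-dimensional bordism group with structure group $\Spin\times_{\bZ/2\bZ}G$, and every character occurs. We also classify the extensions: the Lan--Kong--Wen group of $\Rep(G,z)$ is Pontryagin dual to a relative bordism group. For $\sVec$ this matches the sixteenfold way with Rokhlin's theorem. Finally, we express the Witt group over any symmetric fusion category in terms of the ordinary Witt group and bordism.
\end{abstract}
\maketitle

\section{Minimal nondegenerate extensions}

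A braided fusion category usually contains objects that its braiding cannot detect, and it is natural to enlarge the category until every object is detected. This paper is about how economically that can be done. We work over $\bC$ and refer to \cite{DGNO} for the basic theory. No pivotal or unitary structures are assumed.

The undetected objects of $\cB$, meaning those whose double braiding with every object is the identity, form the \define{M\"uger centre} $Z_2(\cB)$. We reserve $Z_1$ for the Drinfel'd centre. One calls $\cB$ \define{nondegenerate} if $Z_2(\cB)\cong\Vec$ and \define{slightly degenerate} if $Z_2(\cB)\cong\sVec$. In general, Deligne's theorem \cite{Deligne} gives $Z_2(\cB)\cong\Rep(G,z)$, where $G$ is a finite group and $z$ is a central element with $z^2=1$ which acts as the parity operator. The \define{Tannakian} case is $z=1$.

If $\cB\mono\cM$ is a fully faithful braided functor into a nondegenerate braided fusion category, then the centralizer of $\cB$ contains $Z_2(\cB)$, and therefore $\FPdim\cM\geq\FPdim\cB\cdot\FPdim Z_2(\cB)$. M\"uger conjectured, in the unitary setting, that equality can always be achieved \cite[Conjecture~5.2]{Mueger}.

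\begin{definition}
A \define{minimal nondegenerate extension} of $\cB$ is an embedding $\cB\mono\cM$ for which equality holds. These extensions and their equivalences under $\cB$ form a $2$-groupoid $\MNE(\cB)$.
\end{definition}

Two abelian groups attached to a symmetric fusion category $\cE$ govern the problem. Write $\NBFC(\cE)$ for the braided fusion categories with M\"uger centre identified with $\cE$, write $\Witt(\cE)$ for their Witt group \cite{DNO}, and put $\Witt:=\Witt(\Vec)$. A category $\cB\in\NBFC(\cE)$ has a minimal nondegenerate extension exactly when its class vanishes in
$$\coker\bigl(\Witt\to\Witt(\cE)\bigr)$$
\cite{OY,JR}. When it has one, $\pi_0\MNE(\cB)$ is a torsor for the group $\pi_0\MNE(\cE)$ of Lan, Kong, and Wen \cite{LKW}. To answer M\"uger's question is to compute these two groups.

\begin{remark}\label{remark:history}
For $\cE=\Rep(G)$ the two groups are $\H^4(\rB G;\bC^\times)$, by Johnson-Freyd, Ostrik, and Yu \cite{JOY}, and $\H^3(\rB G;\bC^\times)$ \cite{LKW}. For $\cE=\sVec$ they are $0$, by Johnson-Freyd and Reutter \cite{JR}, and $\bZ/16\bZ$ \cite{LKW}. For other $\cE$, Galindo and Venegas-Ram\'irez found a sequence of obstructions, each depending on the choices made before it \cite{GV}, and Nikshych gave a filtration of $\pi_0\MNE(\cE)$ and computed examples \cite{Nik}. The shape of a general obstruction theory is sketched in \S4.4 of \cite{JR}, and the relevant coefficients, twisted supercohomology, also appear in the classification of fusion $2$-categories \cite{Dec,DHJ,TY}. The introduction of \cite{JOY} asks what should replace $\H^4$ when $z\neq1$. In \cite{JF}, which is our starting point, Johnson-Freyd works around the absence of such a theorem in order to construct extensions with integral centralizer.
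\end{remark}

Physics suggests what the answer should be. The category $\cB$ describes a $(2+1)$-dimensional topological order with symmetry $(G,z)$, the obstruction should be its anomaly, and $\pi_0\MNE(\cE)$ was proposed in \cite{LKW} as the group of invertible phases modulo the $E_8$ phase. Anomalies and invertible phases are also expected to be classified by bordism \cite{KTTW,FH}. Much evidence that the two descriptions agree is collected in \cite{ABK,BCHM,BB}. We will prove that they do.

\begin{definition}
A \define{$(G,z)$-structure} on an oriented manifold is a lift of the structure group of its stable tangent bundle along
$$(\Spin\times G)/\langle(-1,z)\rangle\to\SO.$$
Let $\Omega_n(G,z)$ be the bordism group of closed $n$-manifolds with such a structure. Let $\Omega_4^\partial(G,z)$ be the relative bordism group of compact oriented $4$-manifolds with a $(G,z)$-structure on the boundary.
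\end{definition}

The group $\Omega_4(G,z)$ is finitely generated of rank one, and its torsion subgroup is the kernel of the signature. The group $\Omega_4^\partial(G,z)$ is finite, and there is an exact sequence
$$\Omega_4(G,z)\xrightarrow{\ \sign\ }\bZ\to\Omega_4^\partial(G,z)\to\Omega_3(G,z)\to0.$$
The K3 surface is spin, so it defines a class $[K3]\in\Omega_4(G,z)$, of signature $-16$.

\begin{mainthm}
Let $\cE=\Rep(G,z)$ be any symmetric fusion category.
\begin{enumerate}
\item[(a)] There is an isomorphism
$$\coker\bigl(\Witt\to\Witt(\cE)\bigr)\cong\Hom\bigl(\Tors\Omega_4(G,z),\bC^\times\bigr).$$
Thus each $\cB\in\NBFC(\cE)$ determines a character of $\Tors\Omega_4(G,z)$, which is trivial if and only if $\cB$ has a minimal nondegenerate extension. Every character arises from some $\cB$.
\item[(b)] There is an isomorphism of groups
$$\pi_0\MNE(\cE)\cong\Hom\bigl(\Omega_4^\partial(G,z),\bC^\times\bigr).$$
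\item[(c)] If $z\neq1$, then $\Witt(\cE)$ is the pushout of
$$\Witt\longleftarrow\bZ/16\bZ\longrightarrow\Hom\bigl(\Omega_4(G,z)/[K3],\bC^\times\bigr).$$
The generator goes on the left to the class of an Ising category, and on the right to $X\mapsto\zeta^{\sign X}$ for a primitive sixteenth root of unity $\zeta$.
\end{enumerate}
\end{mainthm}

In particular, all braided fusion categories with centre $\Rep(G,z)$ have minimal nondegenerate extensions if and only if $\Omega_4(G,z)\cong\bZ$.

When $z=1$ we have $\Tors\Omega_4(G,1)=\H_4(\rB G;\bZ)$ and $\Omega_4^\partial(G,1)=\H_3(\rB G;\bZ)$, so (a) and (b) are the results of \cite{JOY,LKW} recalled above. We therefore assume $z\neq1$ from now on. In Section~\ref{sec:obstruction} we construct an obstruction class in a twisted cohomology theory built from $\sVec$, and show that it is complete and takes every value. In Section~\ref{sec:bordism} we identify that theory with the dual of bordism, which gives (a) and (c). The difficulty there is a twist that first-order information does not determine; the existence of the Ising category turns out to determine it. Part (b) is proved in Section~\ref{sec:mext}. Our characters are defined by obstruction theory, and we do not prove a state-sum formula for them.

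\section{The obstruction class}\label{sec:obstruction}

Put $H:=G/\langle z\rangle$, so that $\Rep(H)$ is the maximal Tannakian subcategory of $\cE$. Deequivariantization $\cB\mapsto\cB_H$ induces a homomorphism $\Witt(\cE)\to\Witt(\sVec)$. In this section we compute its kernel $\Witt^\triv(\cE)$.

A \define{fusion category over} $\cE$ is a fusion category $\cF$ with a braided functor $\cE\to Z_1(\cF)$ whose composite to $\cF$ is fully faithful. Write $Z_1(\cF/\cE)$ for the centralizer of $\cE$ in $Z_1(\cF)$. By definition $\Witt(\cE)$ is the quotient of the monoid $(\NBFC(\cE),\boxtimes_\cE)$ by the categories $Z_1(\cF/\cE)$. We collect the results about Witt groups that we will use.

\begin{proposition}\label{prop:known}
\mbox{}
\begin{enumerate}
\item \cite{JR} Every slightly degenerate braided fusion category has a minimal nondegenerate extension.
\item \cite[Theorem~3.2]{OY}, \cite[Proposition~4.1]{JR} A category $\cB\in\NBFC(\cE)$ has a minimal nondegenerate extension if and only if $[\cB]$ lies in the image of $\Witt$. If $\cB\mono\cM$ is one, then $[\cB]=[\cM\boxtimes\cE]$.
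\item \cite{LKW} If nonempty, $\pi_0\MNE(\cB)$ is a torsor for $\pi_0\MNE(\cE)$. The group law and the action send $(\cM,\cM')$ to the local modules in $\cM\boxtimes\cM'$ over the canonical algebra in $\cE\boxtimes\cE$, so they add Witt classes. The unit is $Z_1(\cE)$. The map $\psi\mapsto Z_1(\Vec^\psi[H])$ is an isomorphism $\H^3(\rB H;\bC^\times)\cong\pi_0\MNE(\Rep(H))$.
\item \cite[Proposition~5.14]{DNO}, \cite{LKW} The kernel of $\Witt\to\Witt(\sVec)$ is cyclic of order $16$ and is generated by an Ising category $\cI$. The group $\pi_0\MNE(\sVec)$ maps isomorphically onto it.
\item \cite[Proposition~5.8]{DMNO}, \cite[Theorem~1.1 and \S7]{ENO} Consider the Brauer--Picard $3$-groupoid of fusion categories and Morita equivalences, and the $2$-groupoid of Witt-trivial nondegenerate braided fusion categories. The functor $Z_1$ from the first to the second has all homotopy fibres equivalent to $K(\bC^\times,3)$. \qed
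\end{enumerate}
\end{proposition}

The statements in \cite{LKW} are phrased for unitary categories, but their proofs do not use unitarity; see \cite[\S3]{JF}. Note that (1) and (2) make $\Witt\to\Witt(\sVec)$ surjective.

It will be convenient to describe group actions as families. Let $\sK$ be the $2$-groupoid of symmetric fusion categories equivalent to $\sVec$. Every symmetric autoequivalence of $\sVec$ is isomorphic to the identity, and the identity has one nontrivial monoidal automorphism $(-1)^F$. Hence $\sK\simeq K(\bZ/2\bZ,2)$. The $H$-action on $\cE_H\cong\sVec$ is a map
$$\omega:\rB H\to\sK,$$
which classifies the extension $\langle z\rangle\to G\to H$. Let $\sS$ be the $2$-groupoid of slightly degenerate braided fusion categories whose class in $\Witt(\sVec)$ is zero. It maps to $\sK$ by $Z_2$. By the theory of equivariantization \cite[\S4]{DGNO}, a category $\cB\in\NBFC(\cE)$ with $[\cB]\in\Witt^\triv(\cE)$ is the same thing as a lift
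$$b:\rB H\to\sS$$
of $\omega$. Under this correspondence $\boxtimes_\cE$ becomes the product $\boxtimes_\cS$ in the fibre over $\cS\in\sK$.

We next build a principal bundle over $\sS$. To have all coherences available at once, we use the following standard framework. Let $\cat V$ be the presentably symmetric monoidal $(2,1)$-category of small finitely cocomplete $\bC$-linear categories \cite[\S3]{BZBJ}. On finite semisimple module categories over a fusion category, its relative tensor products are the usual ones \cite{DSS}. For $\cS\in\sK$ let $\cat V_\cS$ be the category of $\cS$-modules in $\cat V$. By \cite[\S\S4.8.4--4.8.5]{HA}, the assignment $\cF\mapsto\Mod(\cF)$ is a symmetric monoidal functor from algebras in $\cat V_\cS$ to presentable $\cat V_\cS$-linear categories, and the morphisms $\Mod(\cF)\to\Mod(\cF')$ are the bimodules in $\cat V_\cS$. If one remembers the marked object $\cF\in\Mod(\cF)$, this functor has a right adjoint, which takes endomorphisms of the marked object.

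Define $\sF_\cS$ to be the space whose points are the $\cat V_\cS$-linear categories $\Mod(\cF)$, for $\cF$ a fusion category over $\cS$, and whose paths are the equivalences given by finite semisimple bimodules. It is a commutative monoid under $\boxtimes_\cS$. By the adjunction, a $\cat V_\cS$-linear structure on $\Mod(\cF)$ is a braided functor $\cS\to Z_1(\cF)$. The composite $\cS\to\cF$ is then automatically fully faithful, because an object of $Z_1(\cF)$ lying over $\mathbf1$ has self-braiding $+1$, whereas the odd line $f\in\cS$ has self-braiding $-1$. So a point of $\sF_\cS$ is simply a point $\cF$ of the Brauer--Picard $3$-groupoid together with a braided functor $\cS\to Z_1(\cF)$.

Let $\sU_\cS\subset\sF_\cS$ be the component of the unit. It is a connected infinite loop space, and its loops are the invertible finite semisimple $\cS$-module categories. Thus
$$\pi_1\sU_\cS=\bZ/2\bZ,\qquad\pi_2\sU_\cS=\bZ/2\bZ,\qquad\pi_3\sU_\cS=\bC^\times,$$
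where $\pi_1$ is generated by the category of modules over the Clifford algebra $\Cliff(1)=\mathbf1\oplus f$, and $\pi_2$ is generated by $f$.

The endomorphisms of the identity of $\Mod(\cF)$ are the bimodule endofunctors of $\cF$ that respect the identification of the left and right $\cS$-actions. They form the category $Z_1(\cF/\cS)$. Passing to endomorphism algebras is monoidal on dualizable objects and their equivalences, and the right adjoint above is lax monoidal. Hence $Z_1(-/\cS):\sF_\cS\to\sS_\cS$ is lax symmetric monoidal. Its structure maps
$$Z_1(\cF/\cS)\boxtimes_\cS Z_1(\cF'/\cS)\to Z_1(\cF\boxtimes_\cS\cF'/\cS)$$
are equivalences: a braided functor out of a slightly degenerate category is fully faithful \cite[Corollary~3.26]{DMNO}, and both sides have dimension $(\FPdim\cF)^2(\FPdim\cF')^2/8$. The unit component of $\sS_\cS$ is contractible, so this symmetric monoidal map is invariant under the translation action of $\sU_\cS$.

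Everything here is functorial in $\cS$. Letting $\cS$ vary gives a map $\sF\to\sS$ of spaces over $\sK$, invariant under a bundle of infinite loop spaces $\sU\to\sK$.

\begin{proposition}\label{prop:torsor}
The map $\sF\to\sS$ is a principal $\sU$-bundle.
\end{proposition}
\begin{proof}
Fix $\cC\in\sS$ with centre $\cS$, and let $T$ be the fibre over $\cC$. We must show that $T$ is nonempty and that an orbit map $\sU_\cS\to T$ is an equivalence.

A point of $T$ is a point $\cF$ of the Brauer--Picard groupoid together with a minimal nondegenerate extension $\cC\mono Z_1(\cF)$. By Proposition~\ref{prop:known}(5), $T$ fibres over the Witt-trivial part of $\MNE(\cC)$ with fibre $K(\bC^\times,3)$. By parts (1)--(4), $\cC$ has sixteen minimal nondegenerate extensions, and their Witt classes run once through the kernel of $\Witt\to\Witt(\sVec)$. Exactly one of them, say $\cM=Z_1(\cF)$, is Witt-trivial. So $T$ is connected and $\pi_3T=\bC^\times$, while $\pi_iT=\pi_i\MNE(\cC)$ for $i=1,2$.

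These two groups have order at most two \cite{JR}; here is the reason. Braiding with $f$ gives a $\bZ/2\bZ$-grading $\cM=\cC\oplus\cM_1$. A monoidal automorphism of the identity of $\cM$ which is trivial on $\cC$ is a character of this grading, which accounts for $\pi_2$. A braided autoequivalence of $\cM$ under $\cC$ acts on the invertible $\cC$-module $\cM_1$ by tensoring with an invertible object $a\in\cC$. It preserves double braidings, so $a\in\{\mathbf1,f\}$. If $a=\mathbf1$, the autoequivalence is given by a class in $\H^2(\rB\bZ/2\bZ;\bC^\times)=0$. This accounts for $\pi_1$.

The orbit map is the identity on $\pi_3$. It is injective on $\pi_2$, since $f$ is a nontrivial invertible object of $Z_1(\cF)$. Suppose it were not injective on $\pi_1$. Then the category of $\Cliff(1)$-modules in $\cF$ would be equivalent to $\cF$ as an $\cF$-bimodule in $\cat V_\cS$. Taking bimodule functors out of $\cF$, the category of $\Cliff(1)$-modules in $\cC$ would be equivalent to $\cC$. But $f$ fixes no simple object of a slightly degenerate category \cite[Proposition~2.6]{ENOw}, so the former category has half as many simple objects as the latter. Hence the orbit map is an isomorphism on all homotopy groups.
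\end{proof}

Let $P$ be the local system of spectra on $\sK$ such that $\Sigma^3P$ is the connective delooping of $\sU$. Its homotopy groups are $\pi_0=\bC^\times$ and $\pi_{-1}=\pi_{-2}=\bZ/2\bZ$. For a space $Y$ over $\sK$, the \define{twisted supercohomology} $\SH^n(Y)$ is $\pi_{-n}$ of the spectrum of sections of $P$ over $Y$. Thus $\SH^4(Y)$ is the group of principal $\sU$-bundles on $Y$, and $\SH^3(Y)$ is the group of homotopy classes of sections of the trivial bundle.

\begin{definition}
Suppose that $\cB$ corresponds to $b:\rB H\to\sS$. Let $O(\cB)\in\SH^4(\rB H)$ be the class of the bundle $b^*\sF$, and let $\sT(\cB)$ be its space of sections.
\end{definition}

The product $\sF_\cS\times\sF_\cS\to\sF_\cS$ covers the product on $\sS_\cS$ and is equivariant along the addition of $\sU_\cS$. Therefore
$$O(\cB\boxtimes_\cE\cB')=O(\cB)+O(\cB').$$
If $\cB=Z_1(\cF/\cE)$, then $\cB_H\cong Z_1(\cF_H/\cE_H)$ equivariantly \cite[Proposition~2.10]{ENOw}. So the fusion category $\cF_H$ with its $H$-action is a point of $\sT(\cB)$, and $O(\cB)=0$.

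\begin{proposition}\label{prop:sections}
There is a bijection between $\pi_0\sT(\cB)$ and the set of Witt-trivial elements of $\pi_0\MNE(\cB)$. When $\cB=Z_1(\cF/\cE)$, it sends the section $\cF_H$ to the extension $\cB\mono Z_1(\cF)$.
\end{proposition}
\begin{proof}
By the description of the fibres above, a section consists of two pieces of data. The first is an $H$-equivariant minimal nondegenerate extension $\cB_H\mono\cM_0$ with $\cM_0$ Witt-trivial. The second is a lift of the resulting map $\rB H\to\rB\Aut(\cM_0)$ to the Brauer--Picard groupoid. After equivariantizing, the first datum is an embedding $\cB\mono\cD$, where $Z_2(\cD)=\Rep(H)$, $\FPdim\cD=2\FPdim\cB$, and $\cD_H$ is Witt-trivial.

A Witt-trivial minimal extension $\cB\mono\cM$ also determines such a $\cD$, namely the centralizer of $\Rep(H)$ in $\cM$; here $[\cD_H]=[\cM]$. Counting dimensions shows that the extensions which determine a given $\cD$ are exactly the minimal nondegenerate extensions of $\cD$. So it suffices to find a bijection, natural under equivalences of $\cD$, from homotopy classes of lifts to $\pi_0\MNE(\cD)$.

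This is the Tannakian theory. Write $\cD_H=Z_1(\cA)$. A lift is a faithfully $H$-graded extension $\tilde\cA$ of $\cA$ inducing the given action on $Z_1(\cA)$ \cite[Theorem~7.7]{ENO}. The centralizer of $\Rep(H)$ in $Z_1(\tilde\cA)$ is canonically $Z_1(\cA)^H=\cD$ \cite[\S3]{GNN}, and we send the lift to $\cD\mono Z_1(\tilde\cA)$. Both sets are nonempty precisely when the class $O_4(\cD)\in\H^4(\rB H;\bC^\times)$ obstructing a lift vanishes \cite{GV,JOY}. In that case both are torsors for $\H^3(\rB H;\bC^\times)$, by parts (5) and (3) of Proposition~\ref{prop:known}. A class $\psi$ replaces $\tilde\cA$ by the diagonally graded part of $\tilde\cA\boxtimes\Vec^\psi[H]$, whose Drinfel'd centre is the product of $Z_1(\tilde\cA)$ and $Z_1(\Vec^\psi[H])$ in the sense of (3). So the map is equivariant, hence bijective.

For the section $\cF_H$, the graded extension is $\cF_H\rtimes H$. Its standard Morita equivalence with $(\cF_H)^H=\cF$ identifies the Drinfel'd centres compatibly with their common subcategory $Z_1(\cF_H)^H$. This gives the last claim.
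\end{proof}

\begin{proposition}\label{prop:iso}
The map $O:\Witt^\triv(\cE)\to\SH^4(\rB H)$ is a well-defined isomorphism.
\end{proposition}
\begin{proof}
It is well defined because $O$ is additive and kills every $Z_1(\cF/\cE)$. If $O(\cB)=0$, then $\cB$ has a Witt-trivial minimal nondegenerate extension by Proposition~\ref{prop:sections}, and so $[\cB]=0$ by Proposition~\ref{prop:known}(2).

For surjectivity we adapt the Tannakian construction of \cite{JOY}, reviewed in \cite[\S2]{JF}. Let $\alpha\in\SH^4(\rB H)$. We first find a surjection of finite groups $\tilde H\epi H$ that kills $\alpha$. Present $H$ as a quotient of a finitely generated free group, and let $\tilde H$ run over the intermediate finite quotients. A free profinite group has cohomological dimension at most one. So the colimit of the groups $\H^p(\rB\tilde H;A)$ vanishes for $p\geq2$ and $A$ torsion, and therefore also for $A=\bC^\times$. The group $\SH^4$ has a natural finite filtration by subquotients of $\H^2$, $\H^3$, and $\H^4$. Hence $\alpha$ dies on some $\tilde H$. Let $\Gamma$ be the kernel of $\tilde H\to H$.

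Let $E\to\rB H$ be the principal $\sU$-bundle with class $\alpha$. Choose a trivialization over $\rB\tilde H$, that is, a map $t:\rB\tilde H\to E$ over $\rB H$. Over a point $x\in\rB H$, with $\cS=\omega(x)$, it restricts to a map $t_x:Y_x\to E_x$, where $Y_x\simeq\rB\Gamma$. Each $p\in E_x$ gives a map $p-t_x:Y_x\to\sU_\cS$, which is a diagram of $\cat V_\cS$-linear categories. Put
$$\Theta(p):=\operatorname*{colim}_{Y_x}\,(p-t_x).$$
We claim that $\Theta(p)\in\sF_\cS$. Since $E_x$ is connected, we may assume that $p-t_x$ preserves basepoints. It then amounts to a monoidal assignment $\gamma\mapsto\mathcal L_\gamma$ of invertible $\cS$-module categories to the elements of $\Gamma$. The colimit is $\Mod(\cF)$ for the twisted group algebra $\cF=\bigoplus_\gamma\mathcal L_\gamma$; see \cite[\S7]{CCRY}. This $\cF$ is the $\Gamma$-graded extension of $\cS$ associated with that assignment by \cite[Theorem~7.7]{ENO}, so it is a fusion category over $\cS$.

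The construction is natural in $x$, and it is $\sU$-equivariant because tensor products preserve colimits. We have therefore built an equivariant map $\Theta:E\to\sF$ over $\sK$. Dividing by $\sU$ and using Proposition~\ref{prop:torsor}, we get a lift $b:\rB H\to\sS$ of $\omega$ with $b^*\sF\simeq E$. The corresponding category $\cB$ has $O(\cB)=\alpha$.
\end{proof}

\begin{remark}
For the category just constructed, $\cB_H=Z_1(\cF/\cS)$ contains $\Rep(\Gamma)$ and has dimension $2|\Gamma|^2$. The last proof in \cite{JF} shows that such a category is integral. So every obstruction is already realized by an integral category. By Proposition~2.1 of \cite{JF}, this recovers the existence of nondegenerate extensions with integral centralizer.
\end{remark}

\section{The comparison with bordism}\label{sec:bordism}

We now introduce a second local system $Q$ on $\sK$, defined by topology, and prove that $P\simeq Q$.

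Let $I$ be the spectrum characterized by $[X,I]=\Hom(\pi_0X,\bC^\times)$, and write $I^X$ for the mapping spectrum. Regard $w_2$ as a map $\rB\SO\to\sK$. The Thom spectra of its fibres form a local system $\MSpin_\bullet$ on $\sK$ with fibre $\MSpin$. For $Y$ over $\sK$, the colimit of $\MSpin_\bullet$ over $Y$ is the Thom spectrum of $\rB\SO\times_\sK Y$. Write $\Omega_n(Y)$ for its homotopy groups. Since $w_2$ is additive on oriented bundles, there is no need to distinguish normal from tangential structures, and
$$\Omega_n(\sK)=\Omega_n^{\SO},\qquad\Omega_n(\rB H)=\Omega_n(G,z),\qquad\Omega_4(\sK,\rB H)=\Omega_4^\partial(G,z).$$
Define $Q:=\tau_{\geq-2}I^{\MSpin_\bullet}$, and write $Q^n(Y)$ for the associated twisted cohomology groups.

\begin{proposition}\label{prop:Q}
For connected $Y$ over $\sK$ there are natural isomorphisms
\begin{gather*}
Q^n(Y)\cong\Hom(\Omega_n(Y),\bC^\times)\quad(n\leq3),\qquad Q^4(Y)\cong\Hom(\Omega_4(Y)/[K3],\bC^\times),\\
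Q^4(\sK,Y)\cong\Hom(\Omega_4(\sK,Y),\bC^\times).
\end{gather*}
In particular $Q^n(\sK)=0$ for $n=1,2,3$, and $Q^4(\sK)\cong\bZ/16\bZ$ is generated by $X\mapsto e^{2\pi i\sign(X)/16}$.
\end{proposition}
\begin{proof}
The cohomology of $Y$ with coefficients in $I^{\MSpin_\bullet}$ is $\Hom(\Omega_*(Y),\bC^\times)$. We have $\Omega_3^\Spin=0$, and $\Omega_4^\Spin\cong\bZ$ is generated by $[K3]$. So the cofibre $C$ of $Q\to I^{\MSpin_\bullet}$ has homotopy only in degrees $\leq-4$, with $\pi_{-4}C=\Hom(\bZ[K3],\bC^\times)$. Hence $C^n(Y)=0$ for $n\leq3$ and $C^4(Y)=\pi_{-4}C$, while $C^n(\sK,Y)=0$ for $n\leq4$. The long exact sequences give the isomorphisms. Finally, $\Omega_n^\SO$ vanishes for $n=1,2,3$, and the signature identifies $\Omega_4^\SO$ with $\bZ$.
\end{proof}

On the categorical side there is a source of classes over $\sK$. If $\cN$ is nondegenerate and $[\cN]$ lies in the kernel of $\Witt\to\Witt(\sVec)$, then $\cS\mapsto\cN\boxtimes\cS$ is a section of $\sS\to\sK$. Pulling back $\sF$ along it gives a class $o(\cN)\in\SH^4(\sK)$, and
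$$\omega^*o(\cN)=O(\cN\boxtimes\cE).$$
The class $o(\cN)$ is additive in $\cN$. It vanishes when $\cN=Z_1(\cA)$, since then $\cS\mapsto\cA\boxtimes\cS$ is a section of the bundle. So $o$ is a homomorphism on the cyclic group generated by $[\cI]$.

\begin{proposition}\label{prop:ising}
The class $o(\cI)$ restricts nontrivially along the generator $S^2\to\sK$ of $\pi_2\sK$.
\end{proposition}
\begin{proof}
The Witt-trivial minimal extension of $\cI\boxtimes\sVec$ is $\cI\boxtimes\cI^\rev$. A section over $S^2$ would extend $\mathrm{id}\boxtimes(-1)^F$ to a monoidal automorphism $\lambda$ of the identity functor of $\cI\boxtimes\cI^\rev$. The noninvertible simple object $\sigma\in\cI^\rev$ satisfies $\sigma\otimes\sigma\cong\mathbf1\oplus f$. Hence $\lambda_f=\lambda_\sigma^2=\lambda_{\mathbf1}=1$, whereas $(-1)^F$ acts on $f$ by $-1$.
\end{proof}

\begin{proposition}\label{prop:twist}
There is an equivalence $P\simeq Q$ of local systems on $\sK$ which is the identity on $\pi_0=\bC^\times$.
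\end{proposition}
\begin{proof}
We first compare fibres. Let $\bS$ be the sphere spectrum, with $\pi_1\bS$ generated by $\eta$ and $\pi_2\bS$ by $\eta^2$, and put $R:=\tau_{\leq2}\bS$. Since $\tau_{\leq2}\MSpin\simeq R$, the fibre of $Q$ is $J:=I^R=\tau_{\geq-2}I$. That the fibre of $P$ is also $J$ is well known, and we recall why. The identity of $\bC^\times$ defines a map from this fibre to $J$, which is an equivalence provided $\eta$ acts nontrivially on both $\pi_{-1}P$ and $\pi_{-2}P$. In a Picard spectrum, $\eta$ sends an object to its self-braiding. The self-braiding of $f$ is $-1$. The self-braiding of $\Cliff(1)$ is the automorphism $e_1\leftrightarrow e_2$ of $\Cliff(2)$. This negates $e_1e_2$, so it exchanges the two simple graded modules and acts on the module category as tensoring with $f$.

Next we list the possible local systems. The mapping spaces $\operatorname{Map}(J,J)$ and $\operatorname{Map}(J,I)$ agree, so $\pi_n\Aut(J)=\Hom(\pi_{-n}J,\bC^\times)=\pi_nR$ for $n\geq1$. Thus the action of $R$ identifies the identity component of $\Aut(J)$ with the identity component $\mathrm{SL}_1R$ of the units of $R$. As $\sK$ is simply connected,
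$$P\simeq Q\otimes_RL$$
for a local system $L$ of free rank-one $R$-modules, classified by a map $\sK\to\rB\mathrm{SL}_1R$. The target has just two homotopy groups, $\pi_2=\pi_3=\bZ/2\bZ$. We must show that $L$ is trivial.

Both $P$ and $Q$ are nontrivial over $S^2$. For $P$, triviality would extend the odd line to a section over $S^2$, which is impossible because $(-1)^F$ acts on it by $-1$. For $Q$, the vanishing of $Q^1(\sK)$ forces the Atiyah--Hirzebruch differential $\H^0(\sK;\pi_{-1}Q)\to\H^2(\sK;\bC^\times)$ to be nonzero, and its target injects into $\H^2(S^2;\bC^\times)$. So $L$ is trivial over $S^2$. Its classifying map therefore lifts to a class
$$c\in\H^3(\sK;\pi_2R)=\{0,\ \mathrm{Sq}^1\iota\},$$
where $\iota\in\H^2(\sK;\bZ/2\bZ)$ is the fundamental class.

To find $c$, use the Atiyah--Hirzebruch spectral sequences $E_2^{p,q}=\H^p(\sK;\pi_{-q})$ of the three local systems. For $L$, the class $1\in E_2^{0,0}$ has $d_2(1)=0$ and $d_3(1)=c$. Apply the Leibniz rule to the pairing $L\otimes Q\to P$. Multiplication by $1$ identifies the $E_3$ pages of $Q$ and $P$, and on $E_3^{2,2}$ we have
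\begin{equation}\label{eq:d3}
d_3^P(x)=d_3^Q(x)+(-1)^{c\,\cup\,x}\in E_3^{5,0}.
\end{equation}
Here $(-1)^y$ is the image of $y$ under the coefficient map $\bZ/2\bZ\mono\bC^\times$.

In total degree four the $E_2$ page consists of
$$\H^2(\sK;\bZ/2\bZ)=\bZ/2\bZ,\qquad\H^3(\sK;\bZ/2\bZ)=\bZ/2\bZ,\qquad\H^4(\sK;\bC^\times)=\bZ/4\bZ.$$
Since $Q^4(\sK)$ has order $16$, all of these classes survive for $Q$. In particular $d_3^Q(\iota)=0$, and $E_3^{5,0}$ is the whole group $\H^5(\sK;\bC^\times)$. For $P$, Proposition~\ref{prop:ising} says that $o(\cI)$ has leading term $\iota$, so $d_3^P(\iota)=0$ as well. By \eqref{eq:d3}, the class $(-1)^{c\cup\iota}$ is trivial in $\H^5(\sK;\bC^\times)$. But $(-1)^{\iota\cup\mathrm{Sq}^1\iota}$ is nontrivial: pulled back along $w_2$ to the oriented $5$-manifold $\mathrm{SU}(3)/\SO(3)$, it evaluates to $(-1)^{w_2w_3}=-1$. Hence $c=0$.
\end{proof}

Fix such an equivalence once and for all; the choice does not involve $G$. Then $\SH^4(\sK)\cong\bZ/16\bZ$. The class $o(\cI)$ has nonzero image in $\SH^4(S^2)\cong\bZ/2\bZ$, so it is a generator. It is therefore the character $\zeta^{\sign}$ for some primitive sixteenth root of unity $\zeta$, and
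\begin{equation}\label{eq:universal}
o:\ker\bigl(\Witt\to\Witt(\sVec)\bigr)\to\SH^4(\sK)\quad\text{is an isomorphism.}
\end{equation}

\begin{proof}[Proof of parts (a) and (c) of the Main Theorem]
The composite $\Witt\to\Witt(\cE)\to\Witt(\sVec)$ is surjective, with kernel $\bZ/16\bZ$ generated by $[\cI]$. So $\Witt(\cE)$ is the pushout of $\Witt\leftarrow\bZ/16\bZ\to\Witt^\triv(\cE)$. Propositions~\ref{prop:iso}, \ref{prop:twist}, and \ref{prop:Q} identify $\Witt^\triv(\cE)$ with the character group of $\Omega_4(G,z)/[K3]$, and $[\cI\boxtimes\cE]$ goes to $\omega^*o(\cI)=\zeta^{\sign}$. This is (c).

It follows that the cokernel in (a) is dual to the kernel of $\sign:\Omega_4(G,z)/[K3]\to\bZ/16\bZ$. Each element of this kernel has a unique representative of signature zero, so the kernel is $\Tors\Omega_4(G,z)$. The rest of (a) is Proposition~\ref{prop:known}(2).
\end{proof}

The last of the obstructions in \cite{GV} is a class $O_4$ that depends on several choices. We can now say exactly how much of it matters. We take the sign of $O_4$ so that it classifies the bundle in Proposition~\ref{prop:known}(5).

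\begin{proposition}\label{prop:formula}
Let $\cB\in\NBFC(\cE)$, and suppose that the $H$-action on $\cB_H$ extends to a minimal nondegenerate extension $\cM_0$. Let $O_4\in\H^4(\rB H;\bC^\times)$ be the obstruction class of $\cM_0^H$. Then the character of $\cB$ is $X\mapsto\int_XO_4$. In particular, $\cB$ has a minimal nondegenerate extension if and only if $O_4$ integrates to $1$ on every closed $4$-manifold of signature zero with a $(G,z)$-structure.
\end{proposition}
\begin{proof}
The category $\cM_0$ is fusion over $\cE_H$, and $Z_1(\cM_0/\cE_H)=\cB_H\boxtimes\cM_0^\rev$ equivariantly. Hence $[\cB]$ is the image of $[\cM_0^H]$ under $\Witt(\Rep(H))\to\Witt(\cE)$. Replace $\cM_0^H$ by $\cD:=\cM_0^H\boxtimes\cM_0^\rev$. This changes neither $O_4$ nor the class modulo $\Witt$, and now $\cD_H$ is Witt-trivial. The map $\cA\mapsto\cA\boxtimes\cS$ from the Brauer--Picard groupoid to $\sF_\cS$ is equivariant along $K(\bC^\times,3)\to\sU_\cS$. So $O(\cD\boxtimes_{\Rep(H)}\cE)$ is the image of $O_4$ under $\H^4(\rB H;\bC^\times)\to\SH^4(\rB H)$. In terms of $Q$, this last map is dual to the Thom class $\MSpin\to\mathrm H\bZ$, and so it is integration.
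\end{proof}

\begin{remark}
The hypothesis of Proposition~\ref{prop:formula} can fail. Take $G=\langle z\rangle\times H$ with $H=(\bZ/2^n\bZ)^2$, so that $\omega$ is constant and $\omega^*o(\cI)=0$. As $n\to\infty$, the groups $\H^2(\rB H;\bZ/2\bZ)$ have colimit $\H^2(\rB\bZ^2;\bZ/2\bZ)=\bZ/2\bZ$, and the cohomology in degrees $\geq3$ has colimit zero. So for large $n$ there is a class in $\SH^4(\rB H)$ with nonzero leading term in $\H^2$. For a category $\cB$ realizing it, the $H$-action extends to none of the sixteen minimal extensions of $\cB_H$.
\end{remark}

\begin{remark}
Let $G$ be cyclic of order divisible by $4$, and let $x$ generate $\H^1(\rB H;\bZ/2\bZ)$. Then $\omega$ generates $\H^2(\rB H;\bZ/2\bZ)$, the class $x\omega$ generates $\H^3(\rB H;\bZ/2\bZ)$, and $\H^4(\rB H;\bC^\times)=0$. The differential $d_2$ for $Q$ is $\mathrm{Sq}^2+\omega$ \cite{Teichner}, which sends $x$ to $x\omega$. So $\SH^4(\rB H)=\bZ/2\bZ$, generated by $\omega^*o(\cI)$. Thus every category with this centre has a minimal nondegenerate extension, and $\Witt(\cE)=\Witt/2[\cI]$. Since $[\cI]$ is divisible by two in $\Witt$ \cite[\S6.4]{DMNO}, the surjection $\Witt(\cE)\to\Witt(\sVec)$ does not split. The direct sum decomposition of \cite{JOY} therefore has no general analogue for $z\neq1$.
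\end{remark}

\section{The group of minimal extensions}\label{sec:mext}

It remains to prove part (b). By Propositions~\ref{prop:Q} and~\ref{prop:twist}, the character group of $\Omega_4^\partial(G,z)$ is the relative group $\SH^4(\sK,\rB H)$. An element of this group is a principal $\sU$-bundle on $\sK$ together with a section of its pullback to $\rB H$. Since $\SH^3(\sK)=0$, there is an exact sequence of finite groups
\begin{equation}\label{eq:relative}
0\to\SH^3(\rB H)\to\SH^4(\sK,\rB H)\to\SH^4(\sK)\xrightarrow{\ \omega^*\ }\SH^4(\rB H).
\end{equation}

\begin{proposition}
There is an isomorphism of groups $\pi_0\MNE(\cE)\cong\SH^4(\sK,\rB H)$.
\end{proposition}
\begin{proof}
We map one monoid to both groups. Its elements are the equivalence classes of triples $u$ consisting of a nondegenerate category $\cN$, a fusion category $\cF$ over $\cE$, and an equivalence $Z_1(\cF/\cE)\cong\cN\boxtimes\cE$ over $\cE$. Triples are multiplied by forming $\cN\boxtimes\cN'$ and $\cF\boxtimes_\cE\cF'$.

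Given $u$, the nondegenerate subcategory $\cN$ splits off from $Z_1(\cF)$ \cite{Mueger,DGNO}, so that $Z_1(\cF)\cong\cN\boxtimes\cM$. Here $\cM$ is a minimal nondegenerate extension of $\cE$. Put $m(u):=[\cM]\in\pi_0\MNE(\cE)$. The map $m$ is additive, because $Z_1(\cF\boxtimes_\cE\cF')$ is the category of local modules in $Z_1(\cF)\boxtimes Z_1(\cF')$ over the canonical algebra in $\cE\boxtimes\cE$ \cite[Theorem~3.20]{DMNO}. It is surjective, as one sees by taking $\cF=\cM$ and $\cN=\cM^\rev$.

On the other hand, $\cN$ gives the bundle on $\sK$ with class $o(\cN)$, and $\cF_H$ is a section of its pullback to $\rB H$. Let $r(u)\in\SH^4(\sK,\rB H)$ be the class of this pair. The map $r$ is additive too.

We claim that $m(u)=0$ if and only if $r(u)=0$. Either condition forces $\cN$ to be Witt-trivial: the first because $[\cN]=-[\cM]$ in $\Witt$, and the second by \eqref{eq:universal}. So we may write $\cN=Z_1(\cA)$. The bundle on $\sK$ then has the section $\cS\mapsto\cA\boxtimes\cS$, which is its only section up to homotopy because $\SH^3(\sK)=0$. Therefore $r(u)=0$ exactly when $\cF_H$ and $(\cA\boxtimes\cE)_H$ lie in the same component of $\sT(\cN\boxtimes\cE)$. By Proposition~\ref{prop:sections}, this means that $\cN\boxtimes\cM$ and $\cN\boxtimes Z_1(\cE)$ are equivalent as extensions of $\cN\boxtimes\cE$. Taking centralizers of $\cN$, this holds exactly when $\cM\cong Z_1(\cE)$ as extensions of $\cE$. The claim follows.

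If $m(u)=m(v)$, choose $w$ with $m(w)=-m(u)$. The claim gives $r(u)+r(w)=0=r(v)+r(w)$. So $r$ descends along $m$ to a homomorphism
$$\pi_0\MNE(\cE)\to\SH^4(\sK,\rB H),$$
which is injective by the claim.

To finish, we compare orders, using the homomorphism $\pi_0\MNE(\cE)\to\Witt$. By Proposition~\ref{prop:sections}, its kernel is in bijection with $\pi_0\sT(\cE)=\SH^3(\rB H)$. Its image lies in the kernel of $\Witt\to\Witt(\cE)$, by Proposition~\ref{prop:known}(2). Conversely, suppose $[\cN\boxtimes\cE]=0$. Then $O(\cN\boxtimes\cE)=0$, so $\cN\boxtimes\cE$ has a Witt-trivial minimal extension. This has the form $\cN\boxtimes\cM$ with $\cM\in\MNE(\cE)$, and so $[\cN]=-[\cM]$ lies in the image. Thus the image equals $\ker(\Witt\to\Witt(\cE))$, which by \eqref{eq:universal} and Proposition~\ref{prop:iso} is isomorphic to the kernel of $\omega^*$. By \eqref{eq:relative} the two groups have the same order.
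\end{proof}

This completes the proof of the Main Theorem.

\begin{remark}
Suppose that the signatures of closed $4$-manifolds with $(G,z)$-structure form the group $s\bZ$, where $s$ divides $16$; this number is studied in \cite{Teichner}. The proof shows that the image of $\pi_0\MNE(\cE)$ in $\bZ/16\bZ\subset\Witt$ has order exactly $s$. If $G=\langle z\rangle\times H$, then $s=16$ and part (b) reads
$$\pi_0\MNE\bigl(\sVec\boxtimes\Rep(H)\bigr)\cong\bZ/16\bZ\oplus\Hom\bigl(\Omega_3^\Spin(\rB H),\bC^\times\bigr).$$
For $H=\bZ/2\bZ$ this is $\bZ/16\bZ\oplus\bZ/8\bZ$, as computed in \cite{Nik}.
\end{remark}

\begin{remark}
In \cite{FH}, the group of invertible $(2+1)$-dimensional phases with symmetry $(G,z)$ is the degree-four Anderson dual of $(G,z)$-bordism. The Anderson dual of oriented bordism is $\bZ$ in degree four, generated by the $E_8$ phase, and is zero in degree five. The relative bordism groups are finite, so the long exact sequence identifies the group of phases modulo $E_8$ with $\Hom(\Omega_4^\partial(G,z),\bC^\times)$. Part (b) thus says that the classifications of \cite{LKW} and \cite{FH} give isomorphic groups for every finite $(G,z)$.
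\end{remark}

\end{document}
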